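\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\spn}{span}

\title{A Simple Algorithm for Finding a Matroid Basis\\ in the Optimal Number of Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Karp, Upfal, and Wigderson (FOCS 1985, JCSS 1988) asked how many rounds of polynomially many independence queries it takes to find a basis of an $n$-element matroid. They showed that the answer lies between $\Omega((n/\log n)^{1/3})$ and $O(\sqrt n)$. In three recent papers, Khanna, Putterman, and Song lowered the upper bound to $\tilde O(n^{7/15})$, then to $\tilde O(n^{3/7})$, and then to $O((n\log n)^{1/3})$.

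We give a short, self-contained proof that $O((n/\log n)^{1/3})$ rounds suffice. This implies all three bounds and is optimal up to a constant factor. The algorithm takes a random half of the elements and peels circuits from it until what remains is independent. It contracts the remainder, and deletes the elements of the other half that it found to be spanned along the way. A pairing argument shows that each element is contracted or deleted with probability at least $1/2$.
\end{abstract}

\section{Introduction}

The greedy algorithm finds a basis of a matroid by examining the elements one at a time, and each of its decisions depends on the earlier ones. Karp, Upfal, and Wigderson~\cite{KUW85,KUW88} asked how much of this dependence is unavoidable:

\begin{quote}
\emph{If polynomially many independence queries may be asked at once, how many rounds does it take to find a basis of a matroid with $n$ elements?}
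\end{quote}

An \emph{independence query} names a set of elements and is told whether that set is independent. The algorithm has no other access to the matroid, and the queries of a round may depend only on answers from earlier rounds.

Karp, Upfal, and Wigderson gave an $O(\sqrt n)$-round algorithm. They also proved that $\Omega((n/\log n)^{1/3})$ rounds are necessary, even for randomized algorithms on partition matroids. The first improvement was the main theorem of Khanna, Putterman, and Song~\cite{KPS25}, a randomized algorithm with $\tilde O(n^{7/15})$ rounds.\footnote{The notation $\tilde O(\cdot)$ suppresses polylogarithmic factors.} The same authors went on to obtain $\tilde O(n^{3/7})$ rounds~\cite{KPS26a} and, with a considerably simpler analysis, $O((n\log n)^{1/3})$ rounds~\cite{KPS26b}. The last paper also attains $O((n/\log n)^{1/3})$ rounds for partition matroids.

\subsection{Our Contributions}

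We give an elementary proof of the following strengthening of the main theorems of \cite{KPS25,KPS26a,KPS26b}.

\begin{theorem}[Main Result]\label{thm:main}
A basis of any matroid on $n\ge 2$ elements can be found, with probability at least $1-2^{-n}$, by a randomized algorithm that makes $\mathrm{poly}(n)$ independence queries in $O((n/\log n)^{1/3})$ adaptive rounds.
\end{theorem}

By the lower bound of \cite{KUW85,KUW88}, the number of rounds is optimal up to a constant factor. The proof uses only textbook facts about matroids and the inequalities of Markov, Jensen, and Cauchy--Schwarz.

\subsection{Technical Overview}

\subsubsection{Prior Work}

All of the algorithms above shrink the matroid in two ways. They \emph{contract} an independent set, which commits it to the basis, or they \emph{delete} elements that are spanned by the elements they keep.

The work of \cite{KPS25} introduced a decomposition based on the first circuit that appears when elements arrive in random order. One round finds a block that almost always contains this circuit. The block is set aside, and the step is repeated. An anti-concentration argument bounds the number of blocks by $O(n^{1/3})$.

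The difficulty lies in turning blocks into progress. In \cite{KPS25,KPS26a,KPS26b}, each block $S$ has a parameter $\alpha(S)$, the median length at which a random prefix of $S$ becomes dependent. A large value leads to a contraction, and a small value calls for a deletion routine. In \cite{KPS25} this takes a quotient counting bound in the dual matroid and a case analysis over four subroutines. The closest work to ours, \cite{KPS26b}, needs just one deletion routine. It holds out a random $1/\log n$ fraction of a block and looks for independent sets in the rest of the block that span the held-out elements. That enough such sets survive is shown by a density preservation theorem for set families, which rests on the contraction of KL divergence under the up-operator.

\subsubsection{Holding Out Elements Before Decomposing}

Our main idea is to hold out elements \emph{before} computing the decomposition. We decompose only a uniformly random subset $X$ of the ground set. We contract the independent set left over at the end, and we delete every $x\notin X$ that is spanned by one of the independent prefixes seen on the way.

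Suppose that $x\notin X$ is not deleted. Then adding $x$ to $X$ would not have changed any first circuit, so $x$ would have survived to the end and been contracted. Since $X$ and $X\cup\{x\}$ are equally likely, $x$ leaves the matroid with probability at least $1/2$. This observation replaces the parameter $\alpha$, the separate contraction and deletion routines, and the density preservation theorem.

Discarding the elements spanned by a random sample is a classical technique \cite{KKT95,Kar98}. Comparing a sample with the same sample plus one element is the idea behind the sampling lemma of G\"artner and Welzl~\cite{GW01}. Here we apply that comparison to a whole run of the decomposition.

\subsubsection{Counting the Blocks}

We take a block to be simply the union of many sampled first circuits, much as in the partition matroid algorithm of \cite{KPS25}. The reason that there are few blocks is also due to \cite{KPS25}, although we give a different and shorter proof. As the sampling rate rises from $0$ to $1$, the blocks almost always become dependent in the order in which they were peeled. They are disjoint, so they behave independently, and each needs its own window of rates in which to become dependent. On a suitable scale, the window of a block of size $s$ has width about $\sqrt{(\log n)/s}$ or more. With $k$ blocks, some block has size $O(n/k)$ and width $O(1/k)$, which forces $k^3=O(n/\log n)$.

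\subsection{Organization}

Section~\ref{sec:prelim} collects the basic facts. Section~\ref{sec:decomp} describes the decomposition and bounds its rounds. Section~\ref{sec:progress} gives the pairing argument, and Section~\ref{sec:together} deduces Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We abbreviate $S\cup\{x\}$ to $S+x$ and $S\setminus\{x\}$ to $S-x$. The input matroid has $n\ge2$ elements, and we fix $N=n^4$. The current matroid, after some contractions and deletions, is $\M=(E,\I)$, and $m=|E|\le n$. A \emph{sample of $S$ at rate $p$} contains each element of $S$ independently with probability $p$.

\subsection{Matroid Theory}

We use the standard terminology of \cite{Oxl06}. A \emph{basis} is a maximal independent set, a \emph{circuit} is a minimal dependent set, and $\spn(X)$ is the set of elements whose addition to $X$ does not raise its rank. For disjoint $A,D\subseteq E$ with $A$ independent, the matroid $(\M\setminus D)/A$ has ground set $E\setminus(A\cup D)$, and $T$ is independent in it exactly when $T\cup A\in\I$. A query to it is therefore a single query to $\M$.

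\begin{fact}[\cite{Oxl06}]\label{fact:circuit}
If $P$ is independent and $P+y$ is dependent, then $y\in\spn(P)$ and $P+y$ contains exactly one circuit. This circuit consists of the elements $z\in P+y$ for which $P+y-z$ is independent.
\end{fact}

\begin{fact}\label{fact:reduce}
Let $A\subseteq X\subseteq E$ with $A$ independent, and let $D\subseteq\spn(X)\setminus X$. If $B$ is a basis of $(\M\setminus D)/A$, then $A\cup B$ is a basis of $\M$.
\end{fact}

\begin{proof}
The set $A\cup B$ is a maximal independent subset of $E\setminus D$. So it spans $E\setminus D\supseteq X$, and hence also $D$.
\end{proof}

\begin{definition}[First Circuit]
Given an ordering $\sigma$ of $E$ and a set $A\subseteq E$, list the elements of $A$ in the order $\sigma$, and let $P_\sigma(A)$ be the longest independent prefix of this list. If $A$ is dependent, let $y$ be the next element of the list, and let $C_\sigma(A)$ be the unique circuit in $P_\sigma(A)+y$. If $A$ is independent, let $C_\sigma(A)=\emptyset$.
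\end{definition}

\subsection{Probability Theory}

Samples of a small set at nearby rates are hard to tell apart. We use the standard Hellinger affinity bound to express this.

\begin{lemma}\label{lem:affinity}
Let $\F$ be a family of subsets of a finite set $S$, and let $\theta,\theta'\in[0,\pi/2]$. Suppose that a sample of $S$ at rate $\sin^2\theta$ lies in $\F$ with probability at most $\eta$, and a sample at rate $\sin^2\theta'$ lies outside $\F$ with probability at most $\eta$. Then $(\cos(\theta'-\theta))^{|S|}\le2\sqrt\eta$.
\end{lemma}

\begin{proof}
Let $\mu$ and $\mu'$ be the distributions of the two samples. Both are product distributions, so
\[
\sum_{T\subseteq S}\sqrt{\mu(T)\mu'(T)}=(\sin\theta\sin\theta'+\cos\theta\cos\theta')^{|S|}=(\cos(\theta'-\theta))^{|S|}.
\]
By Cauchy--Schwarz, the terms with $T\in\F$ sum to at most $\sqrt{\mu(\F)\mu'(\F)}\le\sqrt\eta$. In the same way, the terms with $T\notin\F$ sum to at most $\sqrt\eta$.
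\end{proof}

\section{Decomposition Algorithm}\label{sec:decomp}

\subsection{Peeling First Circuits}

Algorithm~\ref{alg:peel} removes circuits from a set $X\subseteq E$ until an independent set remains. It also collects, in a set $D$, the elements outside $X$ that it sees to be spanned.

\medskip
\begin{algorithm}[H]
\DontPrintSemicolon
\caption{Peel$(\M,X)$}\label{alg:peel}
$A_1\gets X$, $D\gets\emptyset$\;
\For{$i=1,2,\dots$}{
  Draw a list $\Sigma_i$ of $N$ independent, uniformly random orderings of $E$\;
  Add to $D$ every $x\in E\setminus X$ such that $P_\sigma(A_i)+x$ is dependent for some $\sigma\in\Sigma_i$\;
  $S_i\gets\bigcup_{\sigma\in\Sigma_i}C_\sigma(A_i)$\;
  \lIf{$S_i=\emptyset$}{\Return{$(A_i,D)$}}
  $A_{i+1}\gets A_i\setminus S_i$\;
}
\end{algorithm}
\medskip

We call the nonempty sets $S_1,\dots,S_k$ the \emph{blocks}. They are disjoint and each is dependent. In particular $k\le m$, and the algorithm returns in iteration $k+1$.

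\begin{claim}\label{clm:valid}
Each iteration of Algorithm~\ref{alg:peel} takes one round of $O(n^6)$ queries. Its output $(A,D)$ consists of an independent set $A\subseteq X$ and a set $D\subseteq\spn(X)\setminus X$.
\end{claim}

\begin{proof}
For each $\sigma\in\Sigma_i$ and each prefix $Q$ of $A_i$ under $\sigma$, including the empty one, query $Q$ and every subset of $E$ that differs from $Q$ in one element. There are at most $N(m+1)^2$ such queries. They determine $P_\sigma(A_i)$, the additions to $D$, and, by Fact~\ref{fact:circuit}, $C_\sigma(A_i)$. The algorithm returns only when $A_i$ is independent, and each element of $D$ is spanned by some $P_\sigma(A_i)\subseteq X$.
\end{proof}

\subsection{Bounding the Number of Blocks}

Fix $X$. For the analysis, give each $x\in E$ an arrival time $t_x$, uniform in $[0,1]$ and independent of everything else. Block $S_i$ becomes dependent at time
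\[
\tau_i=\min\bigl\{p:\{x\in S_i:t_x\le p\}\text{ is dependent}\bigr\}.
\]
With the blocks held fixed, let
\[
\eps=\Pr_t\bigl[\tau_i>\tau_{i+1}\text{ for some }1\le i<k\bigr].
\]
Thus $\eps$ is a function of the blocks. We show that it is usually small, and that when it is small there are few blocks.

\begin{claim}\label{clm:ordered}
$\E[\eps]\le m^2/N$.
\end{claim}

\begin{proof}
Let $\rho$ be the ordering of $E$ by arrival time. Fix $x\in E$ and $i\le m$, and condition on any history in which the algorithm reaches iteration $i$. This fixes $A_i$, while $\rho$ and the $N$ orderings in $\Sigma_i$ are still independent and uniform. Writing $q=\Pr_\rho[x\in C_\rho(A_i)]$, we get
\[
\Pr[x\in C_\rho(A_i)\setminus S_i]=q(1-q)^N\le qe^{-qN}\le 1/N.
\]
By a union bound over $x$ and $i$, with probability at least $1-m^2/N$ we have $C_\rho(A_i)\subseteq S_i$ for all $i\le k$. In that case $S_i$ becomes dependent at the same time as $A_i$ does. Since $S_{i+1}\subseteq A_i$, this gives $\tau_i\le\tau_{i+1}$ for all $i<k$.
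\end{proof}

\begin{claim}\label{clm:few}
If $\eps\le1/(8n)$, then $k\le 8+6(m/\ln n)^{1/3}$.
\end{claim}

\begin{proof}
Fix the blocks and assume $k\ge9$. The times $\tau_i$ are independent, because the blocks are disjoint. Each $\tau_i$ has a continuous distribution, so we can choose $p_i=\sin^2\theta_i$, with $\theta_i\in[0,\pi/2]$, such that $\Pr[\tau_i\le p_i]=1/2$.

Let $1<i<k$. Each of the events $\{\tau_i\le p_{i-1}<\tau_{i-1}\}$ and $\{\tau_{i+1}\le p_{i+1}<\tau_i\}$ has probability at most $\eps$. By independence,
\[
\Pr[\tau_i\le p_{i-1}]\le2\eps\qquad\text{and}\qquad\Pr[\tau_i>p_{i+1}]\le2\eps.
\]
As $2\eps<1/2$, it follows that $p_{i-1}<p_i<p_{i+1}$, so the width $\delta_i=\theta_{i+1}-\theta_{i-1}$ is positive. Moreover, $\Pr[\tau_i\le p]$ is the probability that a sample of $S_i$ at rate $p$ is dependent. Lemma~\ref{lem:affinity}, applied to the family of dependent subsets of $S_i$, therefore gives
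\begin{equation}\label{eq:window}
(\cos\delta_i)^{|S_i|}\le2\sqrt{2\eps}\le n^{-1/2}.
\end{equation}

Over the $k-2$ indices $1<i<k$, the sizes $|S_i|$ sum to at most $m$, and the widths $\delta_i$ sum to $\theta_k+\theta_{k-1}-\theta_2-\theta_1\le\pi$. So one of these indices has
\[
\frac{|S_i|}{m}+\frac{\delta_i}{\pi}\le\frac{2}{k-2}.
\]
For this index $\delta_i\le2\pi/7<1$, and hence $\cos\delta_i\ge1-\delta_i^2/2\ge e^{-\delta_i^2}$. Now \eqref{eq:window} yields
\[
\frac{\ln n}{2}\le|S_i|\,\delta_i^2\le\frac{8\pi^2m}{(k-2)^3}.
\]
Since $16\pi^2<6^3$, we conclude that $k-2\le6(m/\ln n)^{1/3}$.
\end{proof}

\begin{lemma}\label{lem:rounds}
For every $X\subseteq E$, Algorithm~\ref{alg:peel} takes at most $17+6(m/\ln n)^{1/3}$ rounds in expectation.
\end{lemma}

\begin{proof}
The number of rounds is $k+1$. By Claim~\ref{clm:ordered} and Markov's inequality, $\eps>1/(8n)$ with probability at most $8nm^2/N\le8/n$. Since $k\le n$ always, this event contributes at most $8$ to $\E[k]$. Outside it, Claim~\ref{clm:few} applies.
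\end{proof}

\section{Making Progress With a Random Half}\label{sec:progress}

We now show that, for a random $X$, the output of Algorithm~\ref{alg:peel} covers at least half of the ground set on average. The key point is that an element not spanned by the independent prefix has no effect on the first circuit.

\begin{claim}\label{clm:stable}
Let $A\subseteq E$ and $x\in E\setminus A$. If $P_\sigma(A)+x$ is independent, then $C_\sigma(A+x)=C_\sigma(A)$.
\end{claim}

\begin{proof}
Let $P=P_\sigma(A)$. If $P=A$, then both sides are empty. Otherwise, let $y$ be the element of $A$ that follows $P$. The elements of $A+x$ that precede $y$ form either $P$ or $P+x$, and both sets are independent. Adding $y$ gives a set that contains the circuit $C_\sigma(A)$. By the uniqueness in Fact~\ref{fact:circuit}, this circuit is $C_\sigma(A+x)$.
\end{proof}

\begin{lemma}\label{lem:half}
Let $X$ be a uniformly random subset of $E$, and let $(A,D)=\mathrm{Peel}(\M,X)$. Then $\Pr[x\in A\cup D]\ge1/2$ for every $x\in E$.
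\end{lemma}

\begin{proof}
The lists $\Sigma_1,\Sigma_2,\dots$ consist of orderings of all of $E$ and do not depend on $X$, so we may fix them in advance. Split the subsets of $E$ into pairs $\{Y,Y+x\}$ with $x\notin Y$. It suffices to show that $x\in A\cup D$ for at least one member of each pair.

Let $A_i$ and $S_i$, for $i\le k+1$, be the sets computed in the run on $Y$, and suppose that this run does not put $x$ in $D$. Then $P_\sigma(A_i)+x$ is independent for all $i\le k+1$ and all $\sigma\in\Sigma_i$, so $C_\sigma(A_i+x)=C_\sigma(A_i)$ by Claim~\ref{clm:stable}. By induction on $i$, the run on $Y+x$ enters iteration $i$ with the set $A_i+x$ and computes the same set $S_i$, which does not contain $x$. That run therefore returns $A=A_{k+1}+x$.
\end{proof}

\section{Putting the Pieces Together}\label{sec:together}

The full algorithm repeats this step until no elements are left.

\medskip
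\begin{algorithm}[H]
\DontPrintSemicolon
\caption{FindBasis$(\M)$}\label{alg:basis}
$B\gets\emptyset$\;
\While{the ground set $E$ of $\M$ is nonempty}{
  Draw a uniformly random subset $X\subseteq E$\;
  $(A,D)\gets\mathrm{Peel}(\M,X)$\;
  $B\gets B\cup A$, $\M\gets(\M\setminus D)/A$\;
}
\Return{$B$}\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Claim~\ref{clm:valid} and Fact~\ref{fact:reduce}, Algorithm~\ref{alg:basis} returns a basis whenever it stops. Let $m_j$ be the number of elements left after $j$ calls to Peel, with $m_j=0$ once the algorithm has stopped. Lemma~\ref{lem:half} gives $\E[m_{j+1}]\le\E[m_j]/2$, so $\E[m_j]\le n2^{-j}$. By Lemma~\ref{lem:rounds} and the inequalities of Markov and Jensen, the expected total number of rounds is at most
\[
\sum_{j\ge0}\left(17\Pr[m_j\ge1]+6\,\E\left[\Bigl(\frac{m_j}{\ln n}\Bigr)^{1/3}\right]\right)
\le17\sum_{j\ge0}\min\{1,n2^{-j}\}+6\Bigl(\frac{n}{\ln n}\Bigr)^{1/3}\sum_{j\ge0}2^{-j/3}.
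\]
This is at most $T=17(\log_2n+3)+30(n/\ln n)^{1/3}=O((n/\log n)^{1/3})$.

Run $n$ independent copies of Algorithm~\ref{alg:basis} in parallel for $\lceil2T\rceil$ rounds, and output the answer of any copy that has stopped. By Markov's inequality, each copy stops in time with probability at least $1/2$. We therefore obtain a basis with probability at least $1-2^{-n}$, using $O(n^7)$ queries per round.
\end{proof}

\begin{remark}
The union bound argument of \cite{KPS25} also derandomizes this algorithm. With $c$ copies the failure probability is at most $2^{-c}$, so one fixed choice of the randomness works for every member of any given class of fewer than $2^c$ matroids on the ground set. Hence every class of $2^{\mathrm{poly}(n)}$ matroids, such as the partition matroids, has a non-uniform deterministic algorithm with $\mathrm{poly}(n)$ queries and $O((n/\log n)^{1/3})$ rounds.
\end{remark}

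\section{Conclusions}

Together with the lower bound of \cite{KUW85,KUW88}, Theorem~\ref{thm:main} shows that the randomized round complexity of finding a matroid basis with polynomially many independence queries is $\Theta((n/\log n)^{1/3})$. Once the decomposition is run on a random half of the elements, its own prefixes supply all the contractions and deletions that are needed. Our argument does not settle the deterministic round complexity for general matroids, which are too numerous for the union bound above.

\end{document}
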